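\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\bC}{\mathbf C}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Special Lagrangian submanifolds\\ asymptotic to a pair of planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the special Lagrangian integral cycles in $\CC^n$ that have a tangent cone at infinity consisting of two planes meeting in codimension at least three. They are pairs of planes, cylinders over Lawlor necks and cylinders over Joyce's paraboloids. No smoothness, exactness or rate of convergence is assumed, and the intersection of the planes may have any dimension. As a consequence, every singular point of a special Lagrangian cycle close to such a cone has a unique tangent cone, which is again a pair of planes.

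\textbf{MSC 2020:} 53C38; 35J60; 35B40; 49Q05
\end{abstract}

\section{Introduction}

Let $z_j=x_j+iy_j$ be the coordinates of $\CC^n$, $\omega=\sum dx_j\wedge dy_j$ and $\Omega=dz_1\wedge\dots\wedge dz_n$. An oriented $n$-plane is special Lagrangian if it is the image of $\R^n$ under $SU(n)$. We regard these planes as unit $n$-vectors and denote their set by $\mathcal G$. A \emph{special Lagrangian cycle} is a locally integral $n$-current $T$ without boundary whose tangent plane $\vec T$ belongs to $\mathcal G$ almost everywhere. In 1982, Harvey and Lawson \cite{HL} showed that such cycles minimize area, and that a gradient graph $x+iDu(x)$ is special Lagrangian up to a unitary rotation exactly when
\begin{equation}\label{SLE}
\sum_{j=1}^n\arctan\lambda_j(D^2u)=C_0
\end{equation}
for a constant $C_0$. We write $T_R$ for the image of $T$ under $X\mapsto X/R$. A limit of $T_R$ along a sequence $R\to\infty$ is a tangent cone at infinity.

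A cycle with a single plane as tangent cone at infinity is a plane, and this fact underlies the Bernstein theorem of Yuan \cite{Yuan}. On an exterior domain there is more freedom. For $n\ge3$ and $D^2u\ge-I/\sqrt3$, Li-Li-Yuan \cite{LLY} proved that a solution of \eqref{SLE} satisfies
\begin{equation}\label{exterior}
D^l\big(u-\tfrac12x^TAx-b\cdot x-c\big)=O(|x|^{2-n-l})\quad\text{for all }l\ge0,
\end{equation}
for some $A,b,c$. Liu-Bao \cite{LB} expanded the remainder, which measures the gap between exterior and entire graphs, and found all radial solutions. The non-quadratic radial solutions are ends of the rotationally symmetric necks of \cite{HL}, which close up by means of a second plane. Thus the first global problem beyond the Bernstein theorem is to find all special Lagrangians that are asymptotic to two planes.

After a rotation in $SU(n)$, two distinct special Lagrangian planes take the form
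\begin{equation}\label{pair}
P_+=\R^n,\qquad P_-=\{(e^{i\phi_1}x_1,\dots,e^{i\phi_m}x_m,x_{m+1},\dots,x_n):x\in\R^n\},
\end{equation}
where $\phi_j\in(0,\pi)$ and $\sum\phi_j=q\pi$ with an integer $1\le q\le m-1$. Exchanging the planes replaces $\phi_j$ by $\pi-\phi_j$ and $q$ by $m-q$. We set
$$
\bC=P_++P_-,\qquad V=P_+\cap P_-,\qquad k=\dim V=n-m .
$$

If $k=0$, the problem has been solved. For $q=1$, Lawlor \cite{Lawlor} found a neck $\mathcal L_\phi\cong S^{m-1}\times\R$ asymptotic to $\bC$. Imagi-Joyce-Oliveira dos Santos \cite{IJO} proved by Floer theory that for $m\ge3$ there are no other smooth exact examples. After extensions by Li-Sz\'ekelyhidi \cite{LS} and Lee \cite{Lee}, Li-Wang \cite{LW} recently removed smoothness and exactness, even among stationary integral cycles. Chang-Qiu-Zhang \cite{CQZ} showed that only planes occur when $2\le q\le m-2$.

If $k\ge1$, the cone is singular along $V$, and the uniqueness theorem of Allard-Almgren \cite{AA} no longer applies. Besides $\mathcal L_\phi\times\R^k$, there is Joyce's example $\mathcal J_\phi\subset\CC^{m+1}$ \cite{Joyce}. It is swept out by paraboloids, and its neck widens without bound along a half-line. Cylindrical tangent cones were studied by Simon \cite{Simon93}, and for exact special Lagrangians by Collins-Li \cite{CL} and Ye \cite{Ye2}. The last two works require the cross-section to have connected link, which excludes $\bC$. See also Li \cite{Li} for tangent cones with immersed links in dimension three.

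Our first result is the classification for every $k$. The submanifolds $\mathcal L_\phi$ and $\mathcal J_\phi$ are given explicitly in \eqref{models}.

\begin{theorem}\label{main}
Let $m\ge3$ and let $T$ be a special Lagrangian cycle in $\CC^n$ with $T_{R_\nu}\to\bC$ for one sequence $R_\nu\to\infty$. Then one of the following holds.
\begin{enumerate}[(i)]
\item $T$ is the sum of a translate of $P_+$ and a translate of $P_-$.
\item $q\in\{1,m-1\}$ and, with the planes labelled so that $q=1$,
$$
T=\mathcal L_\phi\times\R^k\qquad\text{or, if }k\ge1,\qquad T=\mathcal J_\phi\times\R^{k-1},
$$
up to a translation, a dilation and an element of $SU(n)$ preserving $P_\pm$.
\end{enumerate}
\end{theorem}

\begin{remark}
Smoothness, exactness and uniqueness of the tangent cone at infinity are conclusions of the theorem. The list parallels the classification of global solutions of the obstacle problem by Eberle-Figalli-Weiss \cite{EFW}, where ellipsoids, paraboloids and cylinders over them appear. Our proof includes the known case $k=0$ and uses no Floer theory.
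\end{remark}

Our second result describes the singularities that can occur near $\bC$.

\begin{theorem}\label{local}
Let $m\ge3$ and let $T_\nu$ be special Lagrangian cycles in $B_1$ converging to $\bC$. For large $\nu$, each point of $\spt T_\nu\cap B_{1/2}$ either is a regular point of multiplicity one, or has a unique tangent cone, which is a sum of two planes meeting in dimension at most $k$. In particular, if $\bC$ is a tangent cone of a special Lagrangian cycle at a point, then it is the only one.
\end{theorem}

\begin{remark}
The singular points in Theorem \ref{local} need not be crossings of two smooth sheets, since Ye \cite{Ye1} constructed isolated singularities with tangent cone $\bC$ and $k=1$. We do not treat $m=2$. The list is longer there, because the necks in $\CC^2$ have non-exact deformations.
\end{remark}

The proof has two main ingredients. The first is a monotone quantity. To first order, the necks of $T$ act on the two sheets as sources $\pm c$, where $c\ge0$ is a measure on $V$. If $Q$ is the $k\times k$ matrix of small angles between the sheets, then $\sqrt k|Q|+\tr Q$ increases with the scale at a rate that controls $c$. This gives polynomial convergence to $\bC$ and reduces the problem to $k\le1$. The second is an explicit function that is subharmonic on the cycle and vanishes on Lawlor's and Joyce's examples.

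Section \ref{S2} describes the examples and proves two pointwise inequalities. Section \ref{S3} contains the linearization at $\bC$ and the decay estimate. Theorems \ref{main} and \ref{local} are proved in section \ref{S4}. From now on $m\ge3$, and we split $z=(z',z'')\in\CC^m\times\CC^k$, and likewise $x$ and $y$. The index $\sigma=\pm$ labels the planes and also stands for $\pm1$. We write $J$ for multiplication by $i$, $\mu$ for the mass measure of $T$, and $\omega_n$ for the volume of the unit $n$-ball.

\section{Explicit solutions and pointwise inequalities}\label{S2}

In this section we collect the computations that involve no limiting process. In the first two subsections $q=1$.

\subsection{Lawlor necks and Joyce's paraboloids}

For $a_1,\dots,a_m>0$ with $\prod a_j=1$ and $s\in\R$, put
$$
r_j^2=a_j^{-1}+s^2,\qquad P(s)=s^{-2}\Big(\prod_j r_j^2-1\Big),\qquad t=\int_{-\infty}^sP^{-1/2}\in(0,t_*).
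$$
Here $t_*<\infty$. We use $t$ as the variable and set $\theta_j=\int_0^tr_j^{-2}\,dt$ and $\zeta_j=r_je^{i\theta_j}$. By Lawlor \cite{Lawlor} (see also \cite[\S3]{IJO}), the $a_j$ can be chosen so that $\theta_j(t_*)=\phi_j$ for all $j$.

Let $Z=s\sqrt P$. Then $\bar\zeta_j\dot\zeta_j=Z+i$ and $1+Z^2=\prod r_j^2$. Differentiating the second identity gives $\frac d{dt}\arg(i-Z)=\sum\dot\theta_j$, so $\prod\zeta_j=i-Z$. Therefore
\begin{equation}\label{ode}
\dot\zeta_j=-\prod_{l\ne j}\bar\zeta_l,\qquad \ddot\zeta_j=k_j\zeta_j,\qquad k_j=|\dot\zeta_j|^2\sum_{l\ne j}r_l^{-2}.
\end{equation}
Moreover $\zeta_j(t_*-t)=e^{i\phi_j}\overline{\zeta_j(t)}$, and
\begin{equation}\label{ends}
r_j\sim|s|,\qquad t\sim\frac{|s|^{2-m}}{m-2},\qquad\theta_j\sim\frac{|s|^{-m}}m\qquad\text{as }t\to0 .
\end{equation}
For $p\in\R^m$ write $p\zeta=(p_1\zeta_1,\dots,p_m\zeta_m)$. The two examples are
\begin{equation}\label{models}
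\mathcal L_\phi=\{p\zeta(t):|p|=1\},\qquad
\mathcal J_\phi=\Big\{\Big(p\zeta(t),\frac{s^2-|p|^2}2+it\Big):p\in\R^m\Big\},\qquad 0<t<t_*.
\end{equation}
They are connected and properly embedded. Both have tangent cone $\bC$ at infinity, as one sees by replacing $s$ by $Rs$ in the first and $(p,s)$ by $\sqrt R(p,s)$ in the second.

\begin{lemma}\label{leaf}
For $k=0$ let $U=\CC^n\setminus(P_+\cup P_-)$ and $\mathcal M=\{p\zeta(t):p\neq0\}$. For $k=1$ let $U=\{0<y_n<t_*\}$ and $\mathcal M=\{(p\zeta(t),x_n+it)\}$. Let $T$ be a special Lagrangian cycle in $\CC^n$ of density two at infinity, with $\emptyset\ne\spt T\cap U\subset\mathcal M$. Then $T$ is a dilate of $\mathcal L_\phi$ if $k=0$, and a translate of $\mathcal J_\phi$ if $k=1$.
\end{lemma}

\begin{proof}
The set $\mathcal M$ is a closed $(n+1)$-dimensional submanifold of $U$. The dilates or translates in question are the level sets of $G=|p|^2/2$, respectively $G=x_n+(|p|^2-s^2)/2$. On $\mathcal M$ we have $\omega=dG\wedge dt$. Relative to the coordinate volume form, $\Omega\wedge dt$ equals $i-Z$, and $\Omega\wedge dG$ equals the real number $\sum p_j^2|\dot\zeta_j|^2+k(1+Z^2)$. So the Lagrangian planes tangent to $\mathcal M$ are the kernels of linear combinations of $dG$ and $dt$, and only $\ker dG$ is special Lagrangian.

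It follows that $T\llcorner f(G)$ is a cycle in $U$ for every smooth $f$, and hence so is the restriction of $T$ to any level set. Regular points are dense in $\spt T$ by Allard's theorem, so some level set has positive mass. By the constancy theorem $T$ contains all of it. The remainder is a special Lagrangian cycle of density zero at infinity, and so it vanishes.
\end{proof}

\subsection{A subharmonic function}

For $z\in\CC^n$ and $0<t<t_*$, define
$$
W_j(z,t)=\im\big(\overline{\zeta_j(t)}z_j\big),\qquad F(z,t)=\sum_{j=1}^mW_j^2 .
$$
By \eqref{ode}, $F$ is convex in $t$. It is invariant under $(z_j,t)\mapsto(e^{i\phi_j}\bar z_j,t_*-t)$, so estimates near $P_+$ carry over to $P_-$.

\begin{lemma}\label{subh}
Let $f_1,\dots,f_n$ be an oriented orthonormal basis of a special Lagrangian plane, with $y''(f_a)=0$ for $a<n$. Then for every $h\in\R$,
$$
\sum_{a<n}D^2F\big((f_a,0),(f_a,0)\big)+D^2F\big((f_n,h),(f_n,h)\big)\ge0 .
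$$
\end{lemma}

\begin{proof}
Half of the left side is at least
$$
\sum_{j\le m}\Big(\sum_{a<n}(\im\bar\zeta_jf_a^j)^2+k_jh^2W_j^2+2hW_j\im\bar{\dot\zeta}_jf_n^j\Big)
\ge\sum_{j\le m}\Big(\sum_{a<n}(\im\bar\zeta_jf_a^j)^2-\frac{(\im\bar{\dot\zeta}_jf_n^j)^2}{k_j}\Big).
$$
Let $A$ be the $n\times(n-1)$ matrix with rows $A^l=e^{-i\theta_l}(f_a^l)_{a<n}$, where $\theta_l=0$ for $l>m$. Its columns are orthonormal and its last $k$ rows are real. Let $A_{\hat\jmath}$ be $A$ without row $j$. Since $(f_a^l)\in SU(n)$, each $\bar f_n^j$ equals its cofactor, and \eqref{ode} gives $|\im\bar{\dot\zeta}_jf_n^j|=|\dot\zeta_j||\im\det A_{\hat\jmath}|$. It remains to prove, with $j,l\le m$, that
\begin{equation}\label{kato}
\sum_j\frac{(\im\det A_{\hat\jmath})^2}{\sum_{l\ne j}r_l^{-2}}\le\sum_lr_l^2|\im A^l|^2 .
\end{equation}
For $|\varsigma|\le1$ the matrix $B=\re A+i\varsigma\im A$ is a convex combination of $A$ and $\bar A$, so $\|B\|\le1$. Let $D_{jl}(\varsigma)$ be the determinant of $B_{\hat\jmath}$ with the row $B^l$ replaced by $\im A^l$. Then $\im\det A_{\hat\jmath}=\frac12\int_{-1}^1\sum_{l\ne j}D_{jl}\,d\varsigma$. By the Cauchy-Schwarz inequality, the left side of \eqref{kato} is at most
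$$
\frac12\int_{-1}^1\sum_lr_l^2\sum_{j\ne l}|D_{jl}|^2\,d\varsigma .
$$
For fixed $l$, the $D_{jl}$ are, up to sign, entries of the vector $(\im A^l)\operatorname{adj}B_{\hat l}$. The adjugate of a contraction is a contraction, so $\sum_{j\ne l}|D_{jl}|^2\le|\im A^l|^2$.
\end{proof}

\subsection{A nonnegative form}

The next lemma will give the sign of the measure $c$. The forms in its proof are infinitesimal versions of Nance's calibrations \cite{Nance}, which are used for a related purpose in \cite{CQZ}.

\begin{lemma}\label{form}
Let $q\le m-2$. There are a constant real $n$-form $\Phi$ and a number $\kappa$, with $\kappa>0$ if $q=1$ and $\kappa=0$ if $q\ge2$, such that
\begin{enumerate}[(i)]
\item $\Phi(\tau)\ge\min_\sigma|\tau-\vec P_\sigma|^2$ for all $\tau\in\mathcal G$;
\item $\Phi(\tau)=\sigma\kappa\tr M+O(|M|^2)$ if $\tau$ is the graph of $JM$ over $P_\sigma$, where $M\in\operatorname{End}(P_\sigma)$.
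\end{enumerate}
\end{lemma}

\begin{proof}
For $I\subset\{1,\dots,n\}$, let $\Omega_I$ be obtained from $\bar\Omega$ by replacing $d\bar z_j$ by $dz_j$ for $j\in I$. A plane $\tau=U\R^n$ with $U\in SU(n)$ is determined by the symmetric unitary matrix $S=UU^T$, and $\Omega_I(\tau)$ is its principal minor $S_I$. For $l\notin I$, expansion along row $l$ and the Cauchy-Binet formula give
\begin{equation}\label{minor}
|S_{I\cup l}-S_IS_l|^2\le(1-|S_I|^2)(1-|S_l|^2).
\end{equation}
For $I\cup l\subset\{1,\dots,m\}$ put $\phi_I=\sum_{j\in I}\phi_j$, $w_0=e^{i\phi_I}\sin\phi_l$, $w_2=e^{-i\phi_l}\sin\phi_I$ and $w_1=-w_0-w_2=-\sin(\phi_I+\phi_l)$. Define
$$
\Phi_{I,l}=\re\big[(|w_0|^2+w_1^2+|w_2|^2)\Omega_\emptyset+2\bar w_0w_1\Omega_I+2w_1w_2\Omega_l+2\bar w_0w_2\Omega_{I\cup l}\big].
$$
On $\mathcal G$ this equals
\begin{equation}\label{squares}
\begin{split}
&|w_0(\bar S_I-1)+w_2(S_l-1)|^2\\
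&\quad+\Big\{|w_0|^2(1-|S_I|^2)+|w_2|^2(1-|S_l|^2)+2\re\big[\bar w_0w_2(S_{I\cup l}-S_IS_l)\big]\Big\}.
\end{split}
\end{equation}
The term in braces is nonnegative by \eqref{minor}, and both terms vanish at $P_\pm$. On the graph of $JM$ over $P_\sigma$ we have $\Omega_I=S_I(P_\sigma)(1+2i\sum_{j\in I}M_{jj}-i\tr M)+O(|M|^2)$. Hence $\Phi_{I,l}$ satisfies (ii) with
\begin{equation}\label{kappa}
\kappa=2\sin\phi_I\sin\phi_l\sin(\phi_I+\phi_l).
\end{equation}

Let $\Phi''=\sum_{a>m}\re(\Omega_\emptyset-\Omega_a)$, which satisfies (ii) with $\kappa=0$, and let $\Phi=\Phi''+\sum_{j\ne l}\Phi_{\{j\},l}$. Suppose $\Phi(\tau)=0$. Then $S_{aa}=1$ for $a>m$. Write $S_{jj}-1=s_j(e^{2i\phi_j}-1)$ for $j\le m$. The first term of \eqref{squares} gives $\bar s_j=s_l$ for all $j\ne l$, so all $s_j$ equal one real number $s$. Thus $1-|S_{jj}|^2=4s(1-s)\sin^2\phi_j$. The second term now gives $|S_{jl}|^2\ge4s(1-s)\sin\phi_j\sin\phi_l$. Choose $j$ with $\sin\phi_j$ least and sum over $l\ne j$. Since $m\ge3$, we get $s(1-s)=0$, so $\tau=\vec P_\pm$.

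These two minima are nondegenerate. Indeed, for $S=e^{2iB}$ with $B$ small, real and symmetric, the quadratic part of $\Phi$ is at least
$$
2\sum_{a>m}\sum_bB_{ab}^2+4\sum_{j\ne l}\Big(|w_0B_{jj}-w_2B_{ll}|^2+\sin^2\phi_l\sum_{b\ne j,l}B_{jb}^2\Big).
$$
If this vanishes, then $B$ is diagonal and, as above, each $e^{-i\phi_j}B_{jj}$ is real, so $B=0$. The case of $P_-$ is symmetric. Hence a multiple of $\Phi$ satisfies (i). If $q=1$, then $\kappa>0$ by \eqref{kappa}.

Let $2\le q\le m-2$. After exchanging the planes we may assume $\kappa\ge0$. If $\phi_I<\pi<\phi_I+\phi_l$ for some $I$ and $l\notin I$, we add a multiple of $\Phi_{I,l}$ to make $\kappa=0$.

Otherwise, order the $\phi_j$ increasingly. Then $\phi_1+\dots+\phi_h=\pi$ for some $2\le h<m$, and the choice $I=\{2,\dots,h\}$, $l=m$ shows that $\phi_m=\phi_1$. So all $\phi_j$ equal $\pi/h$, and $m=qh\ge h+2$. The form $\Phi_0=\Phi''+\sum\re(\Omega_\emptyset-\Omega_I)$, summed over $I\subset\{1,\dots,m\}$ with $|I|=h$, is nonnegative on $\mathcal G$ and satisfies (ii) with $\kappa=0$. Its minima at $P_\pm$ are nondegenerate, because the quadratic part of $1-\re S_I$ is $2(\sum_IB_{jj})^2+2\sum_{j\in I,b\notin I}B_{jb}^2$. Its other zeros are the $h-2$ planes $e^{i\pi r/h}\R^m\times\R^k$ with $2\le r<h$.

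Consider combinations of the coefficients of the polynomial $\varsigma\mapsto\bigwedge_{j\le m}(dx_j+\varsigma dy_j)\wedge dx''$. On the planes $e^{i\theta}\R^m\times\R^k$ they give every homogeneous polynomial of degree $m$ in $(\cos\theta,\sin\theta)$. By Hermite interpolation, one such combination $\Psi$ has double zeros at $\theta=0,\pi/h$ and is positive at the other zeros of $\Phi_0$. By symmetry in $j$, its whole differential vanishes at $P_\pm$. A multiple of $\Phi_0+\eps\Psi$, with $\eps>0$ small, has the required properties.
\end{proof}

\section{Linearization at a pair of planes}\label{S3}

In this section $q\le m-2$, which can be arranged by relabelling. We derive the linearized equation in subsection \ref{S32} and the decay estimate in subsection \ref{S33}.

\subsection{Preliminaries}

We use the following standard facts \cite{Allard,Simon}. Special Lagrangian cycles with locally bounded mass form a compact class, in which convergence of currents implies convergence of varifolds and of supports. The convergence is smooth near a multiplicity one regular point of the limit. For a minimal graph with small gradient, the $L^1$ norm controls all interior derivatives. Affine functions $f$ are harmonic on $T$, that is, $\int\nabla f\cdot\nabla\varphi\,d\mu=0$, where $\nabla$ is the tangential gradient.

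Let $f\ge0$ be a convex nondecreasing function of a smooth function whose Hessian has nonnegative trace on $\vec T$, or the norm of an affine map. Then $f$ satisfies the mean value inequality
\begin{equation}\label{mv}
f(X)\le\frac1{\omega_nr^n}\int_{B_r(X)}f\,d\mu\qquad\text{for }X\in\spt T.
\end{equation}
The usual iteration gives $\sup_{B_R\cap\spt T}f^p\le C_pR^{-n}\int_{B_{2R}}f^p\,d\mu$ for every $p>0$.

Let $\Gamma$ be the fundamental solution in $\R^n$, with $\Delta\Gamma=\delta_0$.

\begin{lemma}\label{divcurl}
Consider vector fields $Y\in L^1_{loc}$ in a ball of $\R^n$, or in $\R^n$, such that $\dv Y$ and $\curl Y$ are measures.
\begin{enumerate}[(a)]
\item A sequence that is bounded in the sense of distributions, and for which these measures are locally bounded, is precompact in $L^1_{loc}$.
\item If $\curl Y$ is supported in $\{x'=0\}$, then $\curl Y=0$.
\item Let $\beta\in(0,1)\cup(1,2]$. If $(|\dv Y|+|\curl Y|)(B_R)\le CR^{n-\beta}$ for $R\ge1$ and $\int_{B_R}|Y|=o(R^{n+1})$, then $\int_{B_R}|Y-b|\le CR^{n+1-\beta}$ for $R\ge1$ and some constant $b$.
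\end{enumerate}
\end{lemma}

\begin{proof}
Locally, $Y$ is a harmonic field plus a sum of convolutions of $\dv Y$ and $\curl Y$ with first derivatives of $\Gamma$. This gives (a). For (c) we form the convolutions on all of $\R^n$. If $\beta<1$, we subtract from the kernel its value at $x=0$ for sources outside $B_1$. Summation over dyadic annuli gives the stated bound for this part, and the harmonic part is constant by Liouville's theorem.

For (b), let $\varpi_{bc}$ be the components of the curl. Given $b$ and $c$, choose $a\le m$ different from both. Testing $\partial_a\varpi_{bc}+\partial_b\varpi_{ca}+\partial_c\varpi_{ab}=0$ with $x_a\varphi$ gives $\int\varphi\,d\varpi_{bc}=0$.
\end{proof}

A \emph{pair} $\bC'=P'_++P'_-$ will consist of two affine special Lagrangian planes in a small fixed compact neighbourhood of $(P_+,P_-)$. It is \emph{linear} if both planes contain $0$. Write $z_j=\xi_j+e^{i\phi_j}\eta_j$ for $j\le m$. Subtracting small affine functions from $\xi$, $\eta$ and $y''$, we obtain affine coordinates $(\xi,\eta,x'',v)$, depending smoothly on $\bC'$, in which
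$$
P'_+=\{\eta=0,\ v=\ell(x'')\},\qquad P'_-=\{\xi=0,\ v=-\ell(x'')\}.
$$
Here $\ell:\R^k\to\R^k$ is a small affine map. Define projections onto $P'_\pm$ by
$$
\pi_+=(\xi,0,x'',\ell(x'')),\qquad \pi_-=(0,\eta,x'',-\ell(x'')),
$$
and put
$$
e_\sigma=|\vec T-\vec P'_\sigma|^2+|X-\pi_\sigma X|^2,\qquad e=\min(e_+,e_-).
$$
We split $\spt T$ into disjoint sets $A_\pm$ with $e=e_\sigma$ on $A_\sigma$.

Since $\pi_\sigma$ has rank $k$ on $P'_{-\sigma}$, its restriction to $\vec T$ has $m$ singular values of size $O(|\vec T-\vec P'_{-\sigma}|)$. As $m-1\ge2$, every form $\beta$ of degree $n-1$ or $n$ satisfies
\begin{equation}\label{rank}
\big|(\pi_\sigma^*\beta)|_{\vec T}\big|\le C_\eps|\beta|\,e\qquad\text{on }A_{-\sigma}\cup\{e_\sigma\ge\eps\}.
\end{equation}
We measure the distance from $T$ to $\bC'$ by
$$
N(T,\bC')=\int_{B_1}e\,d\mu+\sup\big\{(T-\bC')(\alpha):\alpha\in C_c^\infty(B_1),\ \|\alpha\|_{C^3}\le1\big\}.
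$$
No square root is taken in the first term. The reason is that a neck of width $\rho$ along $V$ contributes about $\rho^m$ to each of the two terms.

\subsection{The linearized equation}\label{S32}

\begin{proposition}\label{blow}
Let $T_\nu$ be special Lagrangian cycles in $B_1$ and let $\bC_\nu\to\bC$ be pairs with $N(T_\nu,\bC_\nu)\le\delta_\nu$, where $0<\delta_\nu\to0$. After passing to a subsequence, there are $u_\sigma\in W^{1,1}_{loc}(P_\sigma\cap B_1)$ and a measure $c\ge0$ on $V\cap B_1$ with the following properties.
\begin{enumerate}[(a)]
\item Uniformly for $\alpha$ bounded in $C^3$ and supported in a fixed compact subset of $B_1$,
$$
\delta_\nu^{-1}(T_\nu-\bC_\nu)(\alpha)\to\dot T(\alpha)=\sum_\sigma\int_{P_\sigma}\iota_{J\nabla u_\sigma}d\alpha .
$$
\item $\Delta u_\pm=\pm c$ and $\dot T(\varphi\Phi)=2\kappa\int\varphi\,dc$. The measures $e\mu/\delta_\nu$ converge to a measure $\mathfrak e\le Cc$, and $\|\nabla u_\sigma\|_{L^1(B_{3/4})}+c(B_{3/4})\le C$. Here $C$ depends only on $\bC$. If $\kappa=0$, then $c=0$.
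\item Let $\lambda_\nu$ be the norm of the affine map $\ell_\nu$. Either $\lambda_\nu=O(\delta_\nu)$ and $\nabla''c=0$, or $\lambda_\nu/\delta_\nu\to\infty$, $\ell_\nu/\lambda_\nu\to\hat\ell$ and $\hat\ell\cdot\nabla''c\ge0$ as a distribution. Here $\nabla''$ is the gradient in $x''$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the index $\nu$, write $\bC'$ for $\bC_\nu$, and identify $P'_\sigma$ with $P_\sigma$ by isometries tending to the identity. Fix $s<1$ and a cutoff $\chi\in C^\infty_c(B_1)$ equal to $1$ on $B_s$. The estimates below hold on compact subsets of $B_s$. Since $s$ is arbitrary, those that concern $T$ alone hold on compact subsets of $B_1$. The masses are locally bounded because $\mu=T\llcorner\re\Omega$, and $T\to\bC$.

\emph{Step 1. Projection to the planes.} Fix $\sigma$, write $\pi=\pi_\sigma$, and let $\vol$ be the volume form of $P'_\sigma$. For a smooth function $f$, define $f_\#\in L^1(P'_\sigma)$ by $\int\varphi f_\#=T(\chi f\,\pi^*(\varphi\,\vol))$. By the area formula, $f_\#(x)$ is the sum of $\chi f$ over the fibre of $x$, counted with signs and multiplicities. Since $\partial T=0$, a test vector field $Z$ on $P'_\sigma$ satisfies
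\begin{equation}\label{stokes}
\int f_\#\dv Z=-T(\chi\,df\wedge\pi^*\iota_Z\vol)-T(f\,d\chi\wedge\pi^*\iota_Z\vol).
\end{equation}
The last form is supported in a compact set $K\subset B_1\setminus V$ on which $|X-\pi X|$ is bounded below. By \eqref{rank}, the last term is at most $C\|Z\|_\infty\int_Ke\,d\mu$.

Let $\epsilon_a$ be an orthonormal basis of $P'_\sigma$, let $\mathsf y_a=\langle X-\pi X,J\epsilon_a\rangle$, and put $Y_\sigma=\sum(\mathsf y_a)_\#\epsilon_a$. On the graph of $JM$, the form $d\mathsf y_a\wedge\pi^*\iota_{\epsilon_b}\vol$ has the value $M_{ab}+O(|M|^2)$. If the graph is special Lagrangian, then $M$ is symmetric and $\tr M=O(|M|^3)$. So \eqref{rank} and \eqref{stokes} show that $\dv Y_\sigma$ and $\curl Y_\sigma$ are measures of mass $O(\delta)$. The form $\chi\mathsf y_a\pi^*(\varphi\,\vol)$ vanishes on $\bC'$, so $|\int\varphi Y_\sigma|\le C\delta\|\varphi\|_{C^3}$. By Lemma \ref{divcurl}(a), $Y_\sigma/\delta$ converges in $L^1_{loc}$, with a bound on $B_{3/4}$ that depends only on $\bC$.

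Away from $V$, the cycle $T$ consists of two smooth graphs. They are given by $Y_\pm$, because $\pi_\sigma(P_{-\sigma})=V$ in the limit. Interior estimates yield $e=O(\delta^2)$ there. Thus $\mathfrak e$ is supported in $V$, and the last term of \eqref{stokes} is $o(\delta)\|Z\|_\infty$. The divergence and the curl of $\lim Y_\sigma/\delta$ are therefore bounded by $C\mathfrak e$. By Lemma \ref{divcurl}(b),
$$
Y_\sigma/\delta\to\nabla u_\sigma,\qquad\Delta u_\sigma=c_\sigma,\qquad|c_\sigma|\le C\mathfrak e .
$$
Next take $f=1$ in \eqref{stokes}. Since $1_\#=1$ away from $V$, the Poincar\'e inequality gives $\|1_\#-1\|_{L^1}=o(\delta)$.

\emph{Step 2. The height does not concentrate.} Let $\eps$ be small, and let $\mathsf n(x)$ count, with multiplicity, the points of $\{e_\sigma<\eps\}$ in the fibre of $x$. At these points $\chi=1$ and the oriented Jacobian of $\pi$ is at least $1/2$. By \eqref{rank}, the remaining points have an image of measure $O(\delta)$, counted with multiplicity. So $\|\mathsf n-1\|_{L^1}=O(\delta)$, and hence $\int_{\{\mathsf n\ge2\}}\mathsf n=O(\delta)$. Also $\mu\{e\ge\eps\}=O(\delta)$. Consequently, outside a set of $\mu$-measure $O(\delta)$, a point $X\in A_\sigma$ has multiplicity one and is alone in its fibre. At such a point
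$$
H(X):=|X-\pi_\sigma X|\le C|Y_\sigma(\pi_\sigma X)|.
$$
Moreover $H\to0$ uniformly. Indeed, $H\le Cr+o(1)$ in the $r$-neighbourhood $V_r$ of $V$, and $H=O(\delta)$ outside it. Since $Y_\sigma/\delta$ is equi-integrable, we obtain
\begin{equation}\label{height}
\int H\,d\mu=O(\delta),\qquad\int H^2d\mu=o(\delta),\qquad\lim_{r\to0}\limsup_{\nu\to\infty}\frac1\delta\int_{V_r}H\,d\mu=0 .
\end{equation}

\emph{Step 3. Proof of (a).} Let $h_t(X)=\pi X+t(X-\pi X)$, and define
$$
\alpha^\sigma=h_0^*\alpha+\frac d{dt}\Big|_{t=0}h_t^*\alpha
=\pi^*\alpha+\sum_a\mathsf y_a\,\pi^*(\iota_{J\epsilon_a}d\alpha)+d\beta,
$$
where $\beta_X=\alpha_{\pi X}(X-\pi X,d\pi\,\cdot,\dots,d\pi\,\cdot)$. As in \eqref{stokes}, $T(\chi\,d\beta)=o(\delta)\|\alpha\|_\infty$. By Step 1,
$$
T(\chi\alpha^\sigma)=P'_\sigma(\alpha)+\int_{P'_\sigma}\iota_{JY_\sigma}d\alpha+o(\delta)\|\alpha\|_\infty .
$$
On $A_\sigma$ we apply Taylor's formula in $t$ to $\alpha-\alpha^\sigma$, and \eqref{rank} to $\alpha^{-\sigma}$. This gives
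$$
|(\alpha-\alpha^+-\alpha^-)(\vec T)|\le C|\alpha(X)|e+C\|\alpha\|_{C^2}\Big(H\sqrt e+e\sum_\pm|X-\pi_\pm X|\Big).
$$
Hence $|(T-\bC')(\alpha)|\le C\delta\|\alpha\|_{C^2}$. So $(T-\bC')/\delta$ has a limit, and the convergence is uniform on bounded sets of $C^3$. By \eqref{height}, the limit differs from $\dot T$ by a current $\mathcal R$ with $|\mathcal R(\alpha)|\le C\int|\alpha|\,d\mathfrak e$. Thus $\mathcal R$ is an $n$-dimensional cycle of locally finite mass supported in $V$. Since $k<n$, it vanishes \cite[4.1.20]{Federer}.

\emph{Step 4. Proof of (b).} Suppose a constant form $\Psi$ equals $\kappa_\sigma\tr M+O(|M|^2)$ on the graph of $JM$ over $P_\sigma$. Then
$$
\dot T(\varphi\Psi)=-\sum\kappa_\sigma\int\nabla\varphi\cdot\nabla u_\sigma=\sum\kappa_\sigma\int\varphi\,dc_\sigma.
$$
For $\Psi=\im\Omega$ the left side is zero and $\kappa_\pm=1$. So $c:=c_+=-c_-$, and $\dot T(\varphi\Phi)=2\kappa\int\varphi\,dc$.

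Put $\Phi'=\Phi-\sum_\sigma(\Phi-\sigma\kappa\im\Omega)^\sigma$. For a constant form $\Psi$, the form $\Psi^\sigma$ depends only on the 1-jet of $\Psi$ at the point $\vec P'_\sigma$ of the Grassmannian. It has the same 1-jet there, and zero 1-jet at $\vec P'_{-\sigma}$. Hence $\Phi'\to\Phi$, and $\Phi'|_{\mathcal G}$ vanishes together with its differential at $\vec P'_\pm$. By Lemma \ref{form}, $\Phi'(\vec T)\ge\frac12\min_\sigma|\vec T-\vec P'_\sigma|^2$ for large $\nu$.

On $A_\sigma$ the plane $\vec T$ stays away from $\vec P'_{-\sigma}$. Near $V$ this is because both $|X-\pi_\pm X|$ are small, and elsewhere it follows from Step 1. So $e\le C\Phi'(\vec T)+H^2$. Applying (a) to $\varphi\Phi'$ and using \eqref{height}, we get $\mathfrak e\le C\kappa c$. Together with $|c|\le C\mathfrak e$, this proves (b).

\emph{Step 5. Proof of (c).} The affine map $g_\sigma=v-\sigma\ell$ vanishes on $P'_\sigma$ and tends to $y''$. So $(g_\sigma)_\#/\delta\to\nabla''u_\sigma$. On $A_\sigma$ put $g=g_\sigma$ and $G=\nabla g_\sigma$. Then $|g|\le CH$ and $|G|\le C\sqrt e$. By \eqref{mv} and \eqref{height}, we have $|v|+|g|\le C(\lambda+\delta)$ on $\spt T$.

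If $\lambda=O(\delta)$, then $\nabla''u_\sigma$ is locally bounded and harmonic off $V$. It is therefore harmonic, and $\nabla''c=0$.

Now let $\lambda/\delta\to\infty$. We use $|g|^2\le C\lambda H$ in $V_r$ and $|g|^2=O(\delta^2)$ outside. Then \eqref{height} gives
\begin{equation}\label{g2}
\int|g|^2d\mu=o(\lambda\delta).
\end{equation}
Let $\varphi\ge0$ be a test function. Since $v$ and $\ell$ are harmonic, $\int\nabla v\cdot\nabla(\varphi v)-\nabla\ell\cdot\nabla(\varphi\ell)\,d\mu=0$, with summation over the $k$ components. Substituting $v=\sigma\ell+g$, we find
\begin{equation}\label{energy}
\int\big(\varphi|G|^2+g\,G\cdot\nabla\varphi\big)d\mu+\mathsf I=0,\qquad\mathsf I=\sum_\sigma\sigma\int_{A_\sigma}(G\cdot Z+g\,a)\,d\mu,
\end{equation}
where $Z=\nabla(\varphi\ell)+\varphi\nabla\ell$ and $a=\nabla\ell\cdot\nabla\varphi$.

Let $Z_\sigma$ and $a_\sigma$ be the same expressions computed on $P'_\sigma$. They are $O(\lambda)$, and $a_\sigma-\dv Z_\sigma=-\Delta(\varphi\ell)$. Consider the form
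$$
\chi\big(dg_\sigma\wedge\pi_\sigma^*\iota_{Z_\sigma}\vol+g_\sigma\pi_\sigma^*(a_\sigma\vol)\big).
$$
On $A_\sigma$ it differs from $G\cdot Z+g\,a$ by $O(\lambda(|G|+|g|)\sqrt e)$. On $A_{-\sigma}$ it is $O(\lambda(|G|+|g|+\lambda)e)$, by \eqref{rank}. So \eqref{stokes} gives
$$
\mathsf I=-\sum_\sigma\sigma\int(g_\sigma)_\#\,\Delta(\varphi\ell)+o(\lambda\delta)+O\Big(\lambda\int_{\spt\chi}|G|\sqrt e\,d\mu\Big).
$$
In particular $\mathsf I=O(\lambda\delta)$. By \eqref{g2} and \eqref{energy}, $\int\varphi|G|^2d\mu=o(\delta)$ for every $\varphi$. The last error term is therefore also $o(\lambda\delta)$, and
$$
\mathsf I/(\lambda\delta)\to-2\langle\nabla''c,\varphi\hat\ell\rangle.
$$
On the other hand $|\nabla\varphi|^2\le C\varphi$, so \eqref{energy} implies $\mathsf I\le C\int|g|^2d\mu=o(\lambda\delta)$. This proves (c).
\end{proof}

We record two complements to part (a). First, for each test field $Z$ on $P_\sigma\cap B_1$ there is a fixed test form $\alpha$ with $\dot T(\alpha)=\int_{P_\sigma}Z\cdot\nabla u_\sigma$. It is $\chi\sum\mathsf y_a\pi_\sigma^*(Z_a\vol)$, formed with $\bC'=\bC$. Second, moving the planes of $\bC_\nu$ by $O(\delta_\nu)$ changes $u_\sigma$ by a harmonic polynomial of degree at most two. Every such polynomial arises in this way, and linear pairs correspond to homogeneous quadratic ones.

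\subsection{Decay estimate}\label{S33}

We consider radii $R$ with $\mu(B_R)\le3\omega_nR^n$. Put
$$
d(R)=N(T_R,\bC),\qquad N(R)=\min\{N(T_R,\bC'):\bC'\text{ a linear pair}\},
$$
and let $\bC_R$ be any minimizer. Test forms detect the distance between nearby pairs. Hence, for $R\le R'\le\Lambda R$,
\begin{equation}\label{compare}
\begin{gathered}
N(R)+|\bC_R-\bC_{R'}|\le C_\Lambda N(R'),\qquad d(R)\le C_\Lambda d(R'),\\
C^{-1}d(R)\le N(R)+|\bC_R-\bC|\le Cd(R).
\end{gathered}
\end{equation}

For a linear pair, $\ell(x'')=Q(\bC')x''$ with a $k\times k$ matrix $Q(\bC')$. If $P'_\sigma$ is the graph of $JM_\sigma$ over $P_\sigma$, then to first order $Q_{ab}=\frac12(M_+-M_-)_{ab}$ for $a,b>m$.

Let $\chi_*$ be smooth, radial and nondecreasing, equal to $0$ on $B_{1/4}$ and to $1$ outside $B_{1/2}$. The function $K_b=-\Delta(\chi_*\partial_b\Gamma)$ on $\R^n$ has compact support, and $\int fK_b=\partial_bf(0)$ for harmonic $f$. Choose a matrix of test forms $\alpha_*$ with $\dot T(\alpha_*)_{ab}=\frac12\sum_\sigma\sigma\int K_b\,\partial_au_\sigma$. Let $\varphi_*=X\cdot D\chi_*/(n\omega_n|X|^n)$, and define
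\begin{align*}
\widetilde Q(R)&=Q(\bC_R)+(T_R-\bC_R)(\alpha_*),\\
\mathcal E(R)&=\sqrt k\,|\widetilde Q(R)|+\tr\widetilde Q(R)-\frac1{2\kappa}(T_R-\bC_R)(\varphi_*\Phi),
\end{align*}
where $|\cdot|$ is the Hilbert-Schmidt norm. If $k=0$ or $\kappa=0$ we set $\mathcal E=0$. In all cases
\begin{equation}\label{Ebound}
-CN(R)\le\mathcal E(R)\le Cd(R).
\end{equation}

\begin{proposition}\label{three}
There are $\vartheta\in(0,\frac18)$, $\eps_*>0$ and $C_*$, depending only on $\bC$, such that every special Lagrangian cycle in $B_R$ with $d(R)\le\eps_*$ satisfies
$$
N(\vartheta R)\le\tfrac14\big(N(R)+N(\vartheta^2R)\big)+C_*\big(\mathcal E(R)-\mathcal E(\vartheta^2R)\big).
$$
\end{proposition}

\begin{proof}
The constants $\vartheta$ and $C_*$ are fixed at the end. Suppose the inequality fails with $R=1$ along a sequence for which $d(1)\to0$. Then $\delta=N(1)>0$, since otherwise $T$ is a linear pair. Apply Proposition \ref{blow} with the pairs $\bC_1$. Along a subsequence, $N(\vartheta^j)/\delta\to\hat N_j$ for $j=1,2$ and $(\mathcal E(1)-\mathcal E(\vartheta^2))/\delta\to\hat{\mathcal E}$. These limits are finite by \eqref{compare}. Below, $C$ does not depend on $\vartheta$.

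We first estimate $\hat{\mathcal E}$ when $k\ge1$ and $\kappa>0$. By the choice of $\alpha_*$ and part (b), replacing $\bC_{\vartheta^2}$ by $\bC_1$ in the definitions changes $\widetilde Q(\vartheta^2)$ and $\mathcal E(\vartheta^2)$ by $o(\delta)$. Put $\psi=\chi_*(\cdot/\vartheta^2)-\chi_*\ge0$. Then
$$
\delta^{-1}\big(\widetilde Q(1)-\widetilde Q(\vartheta^2)\big)_{ab}\to\frac12\sum_\sigma\sigma\int\partial_au_\sigma\,\Delta(\psi\,\partial_b\Gamma)=\Big\langle\partial_ac,\frac{\psi\,x_b}{n\omega_n|x|^n}\Big\rangle .
$$
In the first alternative of part (c), this limit is zero. In the second, $\hat\ell(x'')=\hat Qx''$ with $\hat Q=\lim\widetilde Q(\vartheta^2)/\lambda$, and the limit has nonnegative inner product with $\hat Q$. By convexity of the norm, $|\widetilde Q(1)|\ge|\widetilde Q(\vartheta^2)|-o(\delta)$ in both cases.

Since $n-k=m$, the trace of the limit is
$$
\frac1{n\omega_n}\int\big(m\psi-x\cdot\nabla\psi\big)|x|^{-n}\,dc.
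$$
The last term of $\mathcal E$ cancels the part containing $\nabla\psi$. As $\psi=1$ on $B_{1/4}\setminus B_{\vartheta^2/2}$, we conclude that
\begin{equation}\label{gain}
c(B_{1/4}\setminus B_{\vartheta^2/2})\le C\hat{\mathcal E}.
\end{equation}
If $k=0$ or $\kappa=0$, both sides vanish. Testing with $\varphi\Phi$ at scale $\vartheta^2$ gives $c(B_{\vartheta^2/2})\le C\vartheta^{2n}\hat N_2$. So
$$
\mathfrak m:=c(B_{1/4})\le C\vartheta^{2n}\hat N_2+C\hat{\mathcal E}.
$$

Write $u_\sigma=\sigma\Gamma*(c\llcorner B_{1/4})+h_\sigma$. Then $h_\sigma$ is harmonic in $B_{1/4}$, and $|D^3h_\sigma|\le C$ in $B_{1/8}$. At scale $r$ the function $u_\sigma$ is replaced by $r^{-2}u_\sigma(r\,\cdot)$, and the gradient of its first part has $L^1(B_1)$ norm at most $Cr^{-n}\mathfrak m$. Put $b=\sum|\nabla h_\sigma(0)|$. Testing $\nabla u_\sigma$ at scale $\vartheta^2$ with a radial function gives
$$
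\vartheta^{-2}b\le C\hat N_2+C\vartheta^{-2n}\mathfrak m .
$$
At scale $\vartheta$ we compare $T$ with the linear pair obtained by tilting $\bC_1$ by $\delta D^2h_\sigma(0)$. The integral of $e$ contributes at most $C\vartheta^{-n-2}\mathfrak m$ to the limit. As $n\ge3$, we get
$$
\hat N_1\le C\big(\vartheta+\vartheta^{-1}b+\vartheta^{-n-2}\mathfrak m\big)\le C\vartheta(1+\hat N_2)+C\vartheta^{1-2n}\hat{\mathcal E}.
$$
This is a contradiction if we choose $C\vartheta\le\frac18$ and $C_*=C\vartheta^{1-2n}$.
\end{proof}

Given $R_0$, put $R_j=\vartheta^jR_0$, $N_j=N(R_j)$ and $d_j=d(R_j)$. We sum Proposition \ref{three} over the radii $R_0,\dots,R_{l-1}$. The terms with $\mathcal E$ telescope, and \eqref{compare} and \eqref{Ebound} give
\begin{equation}\label{sum}
d_l+\sum_{j=0}^lN_j\le C(d_0+N_l)\qquad\text{whenever }d_0,\dots,d_{l-1}\le\eps_* .
\end{equation}

\begin{proposition}\label{decay}
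If $T$ is as in Theorem \ref{main}, then $d(R)\le CR^{-2\gamma}$ for some $\gamma\in(0,1)$ and all $R\ge1$.
\end{proposition}

\begin{proof}
Let $R_0\to\infty$ along the given sequence, so that $d_0\to0$. Let $l$ be the first index with $d_l>\eps_*$ or $R_l\le1$. We claim that $R_l$ stays bounded.

If not, then by the monotonicity formula a subsequence of $T_{R_{l-1}}$ converges to a special Lagrangian cone with $d\le\eps_*$. For a cone, $N$ and $\mathcal E$ can be taken independent of the radius, so Proposition \ref{three} gives $N\le N/2$. The cone is therefore a pair, and $N_l\to0$. Then \eqref{sum} gives $d_l\to0$, which is a contradiction.

Put $S_j=N_0+\dots+N_j$. For $j\le l$, \eqref{sum} gives $S_{j-1}\le(1-C^{-1})S_j+d_0$, and $S_l\le C$. Hence
$$
d_j\le C(d_0+S_j)\le C\big(d_0+(R_l/R_j)^{2\gamma}\big)
$$
for some $\gamma\in(0,1)$. We let $R_0\to\infty$ and use \eqref{compare}.
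\end{proof}

\section{Classification of general solutions}\label{S4}

In this section we prove Theorem \ref{main} in four cases and then deduce Theorem \ref{local}. Let $T$ be as in Theorem \ref{main}, with $q\le m-2$. We identify $P_-$ with $\R^n$ through \eqref{pair}, and write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\epsilon_n$ for the last coordinate vector. By Proposition \ref{decay}, $T$ contains a graph $x+JY_\sigma(x)$ over the part of $P_\sigma$ where $|x|$ is large and $|x'|\ge|x|/10$. By \eqref{mv} and interior estimates,
\begin{equation}\label{Hg}
|y''|\le C\langle X\rangle^{1-\gamma}\ \text{ on }\spt T,\qquad|Y_\sigma(x)|\le C|x|^{1-\gamma}\ \text{ for }|x'|\ge|x|/10 .
\end{equation}

If $\langle X,J\epsilon\rangle$ is constant on $\spt T$ for a unit vector $\epsilon\in V$, then $\epsilon$ is tangent to $T$ almost everywhere, since $T$ is Lagrangian. Then $T$ is the product of $\R\epsilon$ with a special Lagrangian cycle in $\CC^{n-1}$, which satisfies our assumptions with $k-1$ in place of $k$. In this case we say that $T$ \emph{splits}. By induction on $k$, it suffices to treat cycles that do not split.

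\subsection{$2\le q\le m-2$ Case}

Define $N^a(R)$ like $N(R)$, but minimizing over all pairs. Since $\kappa=0$, the functions $u_\sigma$ in Proposition \ref{blow} are harmonic. Moving the planes removes their Taylor polynomials of degree two, and what remains has size at most $C\vartheta$ at scale $\vartheta$. Arguing by contradiction as before, we get $N^a(\vartheta R)\le\frac12N^a(R)$ for a small fixed $\vartheta$ and all large $R$. As $N^a$ is bounded, it vanishes for all large $R$. So $T$ is as in Theorem \ref{main}(i).

In the remaining cases $q=1$.

\subsection{$k\ge2$ Case}

We show that $T$ splits, by the standard three circles argument. Suppose it does not. Then $\|f\|_R^2=R^{-n}\int_{B_R}f^2d\mu$ defines, for large $R$, a norm on the span $\mathcal V$ of $1,y_{m+1},\dots,y_n$.

Let $f_\nu\in\mathcal V$ and $R_\nu\to\infty$, with $\|f_\nu\|_{\Lambda R_\nu}$ bounded. By \eqref{mv}, the functions $f_\nu(R_\nu\,\cdot)$ are locally bounded on $\spt T_{R_\nu}\cap B_\Lambda$. A subsequence converges off $V$ to harmonic functions on $P_\pm$, and these extend across $V$. For $r<\Lambda$, the numbers $\|f_\nu\|^2_{rR_\nu}$ converge to a series $I(r)=\sum_{l\ge0} A_lr^{2l}$ with $A_l\ge0$. At $r=\Lambda$ their lower limit is at least $I(\Lambda)$.

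Fix $\gamma'\in(1-\gamma,1)$. As $\gamma'$ is not an integer, $4^{\gamma'}I(1)+4^{-\gamma'}I(4)>2I(2)$ unless $I=0$. By compactness there is $\bar R$ such that, for $R\ge\bar R$ and $f\in\mathcal V$,
$$
\|f\|_{2R}\ge2^{\gamma'}\|f\|_R\quad\Longrightarrow\quad\|f\|_{4R}\ge2^{\gamma'}\|f\|_{2R}.
$$
In view of \eqref{Hg}, this forces $\|f\|_{2R}\le2^{\gamma'}\|f\|_R$ for all $f\in\mathcal V$ and $R\ge\bar R$.

Since $\dim\mathcal V\ge3$, we can choose $f_\nu$ with $\|f_\nu\|_{R_\nu}=1$ that vanishes at the two points of $T$ lying over $(R_\nu,0,\dots,0)\in P_\pm$. The limit functions are entire and of sublinear growth, so they are constant, and hence zero. This contradicts $I(1)=1$.

\subsection{$k=0$ Case}

Outside a compact set, $T$ consists of two gradient graphs whose potentials solve \eqref{SLE} and have Hessians tending to zero. By \eqref{exterior} and the transversality of the planes, we can translate $T$ so that $Y_\pm=O(|x|^{1-m})$.

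Following the idea of Kiselman's minimum principle \cite{Kiselman}, put
$$
\Psi_\eps(z)=\min_{0<t<t_*}\Big(F(z,t)-\eps\ln\frac{t(t_*-t)}{t_*^2}\Big).
$$
The expression in brackets has positive second derivative in $t$, so the minimizer $t(z)$ is smooth. The value $D^2\Psi_\eps(f,f)$ is the Hessian of this expression in the direction $(f,dt(f))$. We apply Lemma \ref{subh} to a basis with $dt(f_a)=0$ for $a<n$. It shows that $D^2\Psi_\eps$ has nonnegative trace on every special Lagrangian plane. So the decreasing limit $\Psi=\inf_tF$ satisfies \eqref{mv}.

Taking $t=|x|^{2-m}$ or $t=t_*-|x|^{2-m}$ and using \eqref{ends}, we see that $\Psi=O(|x|^{4-2m})$ on both ends. Hence $\Psi=0$ on $\spt T$. If $z\notin P_+\cup P_-$, then $F(z,t)\to\infty$ at both ends of the interval, so the infimum is attained. Thus $\spt T\subset\mathcal M\cup P_+\cup P_-$. If $\spt T\subset P_+\cup P_-$, then $T=\bC$ by the constancy theorem. Otherwise Lemma \ref{leaf} applies.

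\subsection{$k=1$ Case}

We assume that $T$ does not split, and show that it is Joyce's example.

\emph{Step 1. The neck lies in a thin tube.} Suppose \eqref{Hg} holds with some $\gamma\in(0,1]$, and put $\rho=\langle x\rangle^{1-\gamma/2}$. Let $T_{h,r}$ be the image of $T$ under $X\mapsto(X-h\epsilon_n)/r$, where $r\ge1$. Then $\partial_hT_{h,r}(\alpha)=-r^{-1}T_{h,r}(\iota_{\epsilon_n}d\alpha)$. Only the normal part of $\epsilon_n$ contributes, and it has length $|\nabla y_n|$. By Caccioppoli's inequality for $y_n$ and \eqref{Hg}, forms $\alpha$ supported in $B_4$ satisfy
\begin{equation}\label{translate}
|(T_{h,r}-T_{0,r})(\alpha)|\le C\|d\alpha\|_\infty\frac{(|h|+r)^{2-\gamma}}{r^2}.
\end{equation}
So $T_{h,r}$ is close to $\bC$ when $r\ge K\langle h\rangle^{1-\gamma/2}$ and $K$ is large. By Allard's theorem, the graphs $Y_\sigma$ extend with small gradient to $\{|x'|\ge K\rho\}$. We call the graphs over $\{|x'|\ge2K\rho\}$ the \emph{sheets}, and the rest of $\spt T$ the \emph{tube}.

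On the tube $|z'|+|y_n|\le C\langle X\rangle^{1-\gamma/2}$. Covering it by balls, we see that its mass in $B_R$ is at most $CR^{n-m\gamma/2}$. Now apply \eqref{translate} to the forms $\chi\mathsf y_a\pi^*(\varphi\,\vol)$, where $\pi$ is the orthogonal projection to $P_\sigma$ and $\chi$ isolates one sheet. For these $\|d\alpha\|_\infty\le C\|\varphi\|_\infty$, so we obtain an $L^1$ bound for the difference of the graphs of $T_{h,r}$ and $T_{0,r}$. With \eqref{Hg} and interior estimates it gives
\begin{equation}\label{sheet}
|Y_\sigma|/|x'|+|DY_\sigma|\le C\rho^2/|x'|^2\qquad\text{for }|x'|\ge K\rho .
\end{equation}

\emph{Step 2. Decay of the sheets.} Let $\widetilde Y_\sigma$ be $Y_\sigma$ multiplied by a cutoff in $|x'|/\rho$, which is $0$ below $K$ and $1$ above $2K$. We have $\curl Y_\sigma=0$, and \eqref{SLE} gives $\dv Y_\sigma=O(|DY_\sigma|^3)$. Hence
\begin{equation}\label{source}
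|\dv\widetilde Y_\sigma|+|\curl\widetilde Y_\sigma|\le C\min\{1,(\rho/|x'|)^6\}.
\end{equation}
The integral of \eqref{source} over $B_R$ is at most $CR^{n-\beta}$, where $\beta=\frac\gamma2\min\{m,4\}\ge\frac32\gamma$. If $\beta\ne1$, Lemma \ref{divcurl}(c) gives constants $b_\sigma$ with
\begin{equation}\label{L1}
R^{-n}\int_{B_R}|\widetilde Y_\sigma-b_\sigma|\le CR^{1-\beta}\qquad\text{for }R\ge1.
\end{equation}
The last component of $Y_\sigma$ is $y_n$. So \eqref{mv}, the mass bound for the tube and interior estimates show that \eqref{Hg} holds with $\min\{\beta,1\}$ in place of $\gamma$. We repeat this finitely many times, lowering $\gamma$ slightly if $\beta=1$, and reach $\gamma=1$. Then \eqref{L1} holds with $\beta=3/2$ if $m=3$, and with $\beta=2$ if $m\ge4$.

By \eqref{mv}, $y_n$ lies between the last components of $b_+$ and $b_-$. These differ, because $T$ does not split. We apply a translation, a dilation and, if needed, the change of sign of $z_1$ and $z_n$, to arrange that
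$$
b_+=0,\qquad b_-=t_*\epsilon_n,\qquad0\le y_n\le t_*\ \text{ on }\spt T.
$$

\emph{Step 3. The subharmonic function.} For small $\eps>0$ put
$$
t_\eps=\eps+(1-2\eps/t_*)y_n\in[\eps,t_*-\eps],\qquad F_\eps=F(z,t_\eps).
$$
By Lemma \ref{subh}, $F_\eps$ is subharmonic on $T$. For $\eps'<\eps$, the number $t_\eps$ lies between $t_{\eps'}$ and $t_*/2$, and $r_j$ decreases towards $t_*/2$. Since $\dot\theta_j=r_j^{-2}$, it follows that
\begin{equation}\label{epscomp}
\sqrt{F_\eps}\le\sqrt{F_{\eps'}}+\eps|z'|/\min_jr_j(t_\eps).
\end{equation}
So $F_0=\lim_{\eps\to0}F_\eps$ exists in $[0,\infty]$ on $\spt T$. It equals $F(z,y_n)$ where $0<y_n<t_*$.

Take $\eps=R^{1-\beta}$, and put $\mathsf u=|Y_\sigma-b_\sigma|/\eps$ on the sheets. By \eqref{L1}, $\mathsf u$ has bounded mean in $B_{2R}$. On the sheet over $P_+$ we have $t_\eps\le\eps(1+\mathsf u)$ and $|W_j|\le r_j|y_j|+r_j\theta_j|x_j|$. By \eqref{ends}, $r_j\le C\eps^{-1/(m-2)}$ and $\theta_j\le Ct_\eps^{m/(m-2)}$. The other sheet is symmetric. Therefore, on both sheets in $B_{2R}$,
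$$
\sqrt{F_\eps}\le C\Lambda_R(1+\mathsf u)^3,\qquad\Lambda_R=\eps^{\frac{m-3}{m-2}}+R\,\eps^{\frac{m-1}{m-2}}.
$$
On the tube, whose mass is $O(R^{n-3/2})$, we have $\sqrt{F_\eps}\le CR$. The mean value inequality with exponent $1/6$ gives
$$
\sup_{B_R\cap\spt T}F_\eps^{1/6}\le C\Lambda_R^{1/3}+o(1).
$$
If $m\ge4$, then $\Lambda_R\to0$, and so $F_0=0$. If $m=3$, then $\Lambda_R=2$, and we only learn that $M=\sup F_0$ is finite.

\emph{Step 4. The borderline case $m=3$.} Suppose $M>0$. By \eqref{source}, \eqref{L1} and Lemma \ref{divcurl}, there is a sequence $R\to\infty$ along which
$$
R^{1/2}\big(\widetilde Y_\sigma(Rx)-b_\sigma\big)\to\nabla u_\sigma,
$$
in $L^1_{loc}(\R^4)$ and smoothly off $V$. Here $\Delta u_\sigma=c_\sigma$ is a measure on the line $V$. For all $r>0$ we have $|c_\sigma|(B_r)\le Cr^{5/2}$, and the mean of $|\nabla u_\sigma|$ over $B_r$ is at most $Cr^{-1/2}$. So $\nabla u_\sigma=\nabla\Gamma*c_\sigma$, and $u_\sigma$ depends only on $|x'|$ and $x_n$.

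The function $\sigma\partial_nu_\sigma$ is nonnegative and harmonic off $V$, so it is positive there or identically zero. In the second case $c_\sigma$ is invariant under translation. Its bound for small $r$ then gives $c_\sigma=0$ and $\nabla u_\sigma=0$, and we call the sheet degenerate.

Now take $\eps=a_RR^{-1/2}$, where $a_R\to0$ so slowly that $(Y_\sigma(Rx)-b_\sigma)/\eps\to0$ off $V$ on any degenerate sheet. By \eqref{epscomp} and \eqref{ends}, in $B_{2R}$ we have
$$
\sqrt{F_\eps}\le\sqrt M+C\eps R(\eps+|Y_\sigma-b_\sigma|)\ \text{ on the sheets},\qquad\sqrt{F_\eps}\le C\ \text{ on the tube}.
$$
So $\sqrt{F_\eps}$ has bounded mean, and $F_\eps\le C$ in $B_R$ by the mean value inequality. Off $V$, the functions $F_\eps(R\,\cdot)$ converge on the two sheets to real analytic functions $F^\sigma\le M$. On a degenerate sheet $F^\sigma=0$. If the sheet over $P_+$ is not degenerate, then \eqref{ends} gives, with $u=u_+$ and $r=|x'|$,
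$$
F^+=\Big(\frac{u_r}{u_n}-\frac{r\,u_n^2}3\Big)^2 .
$$

Let $b<M$. We apply \eqref{mv} to $(F_\eps-b)_+$ on $B_{R/2}(X)$, let $R\to\infty$, and take the supremum over $X\in\spt T$. This gives
$$
M-b\le C(M-b)\sum_\sigma|\{F^\sigma>b\}\cap B_1|.
$$
So one of the $F^\sigma$, say $F^+$, equals $M$ on a set of positive measure, and by analyticity everywhere. Thus, with $t=u_n>0$,
$$
u_r=wt+rt^3/3\qquad\text{for a constant }w=\pm\sqrt M.
$$
Differentiating in $x_n$ gives $t_r=(w+rt^2)t_n$. The equation $u_{rr}+2u_r/r+u_{nn}=0$ then becomes
\begin{equation}\label{last}
\big(1+(w+rt^2)^2\big)t_n+\frac tr(rt^2+2w)=0 .
\end{equation}
If $t_n$ vanished identically, $t$ would be a positive constant, which \eqref{last} excludes. Near a point where $t_n\ne0$ we regard $x_n$ as a function of $(r,t)$. The equation for $t_r$ gives $x_n=g(t)-wr-r^2t^2/2$ for some function $g$. Comparing with \eqref{last}, we find
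$$
g'(t)-r^2t=\frac1{t_n}=-r^2t-\frac{(1+w^2)\,r}{t(rt^2+2w)} .
$$
So $r/(rt^2+2w)$ does not depend on $r$, which means $w=0$. This contradicts $M>0$.

\emph{Step 5. Conclusion.} We have shown that $F_0=0$ for all $m\ge3$. So $\spt T\cap\{0<y_n<t_*\}\subset\mathcal M$. If this set is not empty, Lemma \ref{leaf} shows that $T$ is a translate of $\mathcal J_\phi$. If it is empty, $T$ is the sum of two cycles lying in $\{y_n=0\}$ and $\{y_n=t_*\}$. Each has density one at infinity and is therefore a plane, so $T$ is as in (i). Theorem \ref{main} is proved. \qed

\subsection{Singularities near a pair of planes}

\begin{proof}[Proof of Theorem \ref{local}]
Suppose the conclusion fails at points $X_\nu\in\spt T_\nu\cap B_{1/2}$. By Allard's theorem, a subsequence converges to a point of $V$. We translate $X_\nu$ to $0$ and use the notation of \eqref{sum} with $R_0=1/4$. Then $d_0\to0$.

Fix a small $\eps_1>0$, and let $l\le\infty$ be the first index with $N_l>\eps_1$. If $l$ is finite, then $N_l\le C\eps_1$ by \eqref{compare}. Induction on $j$ in \eqref{sum} gives, for large $\nu$ and all finite $j\le l$,
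\begin{equation}\label{allscales}
d_j+N_0+\dots+N_j\le C(d_0+\eps_1)\le\eps_* .
\end{equation}

If $l=\infty$, then $N_j\to0$, and the pairs $\bC_{R_j}$ converge by \eqref{compare}. Their limit is the unique tangent cone at $X_\nu$. It is close to $\bC$, so its planes meet in dimension at most $k$. This contradicts the choice of $X_\nu$.

So $l$ is finite, and $l\to\infty$ by \eqref{compare}. A subsequence of $(T_\nu)_{R_l}$ converges to a special Lagrangian cycle $T_\infty$ in $\CC^n$ with $0\in\spt T_\infty$. For $T_\infty$ we have $N(1)\ge\eps_1$, while $\sum_{j\ge0}N(\vartheta^{-j})<\infty$ by \eqref{allscales}. Hence its tangent cone at infinity is a linear pair, whose planes meet in codimension at least $m$.

By Theorem \ref{main}, $T_\infty$ is either smooth and embedded with multiplicity one, or a sum of translates of these two planes. In the second case the translates do not both contain $0$, because $N(1)>0$. In both cases $0$ is a regular point of multiplicity one. By Allard's theorem the same holds for $X_\nu$ when $\nu$ is large, which is a contradiction.

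The last assertion follows by applying the first to rescalings at the given point.
\end{proof}

\end{document}
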